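\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\dist{\mathrm{dist}}
\def\sym{\mathrm{sym}\,}
\def\supp{\mathrm{supp}\,}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathcal{E}}

\begin{document}

\title[$C^{1,\alpha}$ isometric embeddings in every dimension]{$h$-principle for $C^{1,\alpha}$ isometric embeddings with a dimension-free exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study isometric embeddings of $n$-dimensional Riemannian manifolds in low codimension. In codimension one the Nash--Kuiper theorem is known to hold in $C^{1,\alpha}$ for $\alpha<1/(2n-1)$, a range which shrinks to zero as $n$ grows. We prove it for all $\alpha<1/4$, on every compact manifold, in every dimension and in every positive codimension. For three-dimensional domains in codimension one we obtain all $\alpha<1/3$, the range previously known only for surfaces. The main tool is an identity which merges two primitive metrics into one before either of them is added to the immersion.
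\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$, $n\geq 2$, be a smooth compact manifold, with or without boundary, carrying a Riemannian metric $g$. For $u\in C^1(M;\R^m)$ we write $u^\sharp e$ for the pullback of the Euclidean metric, so that $(u^\sharp e)_{ij}=\partial_iu\cdot\partial_ju$. An immersion $u$ is \emph{short} if $u^\sharp e\leq g$ and \emph{isometric} if
\begin{equation}\label{e:iso}
u^\sharp e=g .
\end{equation}
Two classical results describe the solutions of \eqref{e:iso} in low codimension:
\begin{enumerate}
\item[(A)] if $g$ is smooth and $m\geq n+1$, every $C^1$ immersion (embedding) with $u^\sharp e<g$ is a uniform limit of $C^1$ isometric immersions (embeddings) (Nash \cite{Nash}, Kuiper \cite{Kuiper});
\item[(B)] if $g$ is a smooth metric of positive curvature on $S^2$ and $\alpha>2/3$, its $C^{1,\alpha}$ isometric immersions into $\R^3$ are all congruent (Borisov \cite{Bor59}, see also \cite{CDS}).
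\end{enumerate}
One would like to know for which $\alpha$ the $h$-principle (A) survives in $C^{1,\alpha}$. For $m=n+1$ and $g\in C^2$ it has been proved in the following ranges:
\begin{enumerate}
\item[(C)] $\alpha<1/(1+n+n^2)$ locally, as announced by Borisov \cite{Bor65}, and $\alpha<1/(1+n(n+1)^2)$ on compact manifolds (Conti, De Lellis and Sz\'ekelyhidi \cite{CDS});
\item[(D)] $\alpha<1/5$ on the two-dimensional disk (De Lellis, Inauen and Sz\'ekelyhidi \cite{DIS}); this exponent and the local one in (C) were extended to compact manifolds by Cao and Sz\'ekelyhidi \cite{CS};
\item[(E)] $\alpha<1/(1+n^2-n)$ on domains, hence $\alpha<1/3$ for $n=2$ (Cao, Hirsch and Inauen \cite{CHI});
\item[(F)] $\alpha<1/(2n-1)$ on domains (Inauen \cite{Inauen}, who remarks that the result carries over to compact manifolds).
\end{enumerate}
The last range is the best one known so far; see the account in \cite{IL}. Larger exponents are available when the codimension grows with $n$ \cite{Kallen,Zhao,LL,CHIL,IL}.

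All the exponents in (C)--(F) tend to zero as $n\to\infty$. The reason is that the metric error is split into primitive metrics, and these are added to the immersion one after another, or one family after another, with a loss each time. Our aim is to show that this decay is not a feature of the problem.

The new point is that most primitive metrics need not be added to the immersion at all. Up to a symmetric gradient and a small error, two of them can be replaced by a single one, whose phase is a corrugation of one phase by the other. Such mergers can be performed in parallel, and only the outcome of a long sequence of them reaches the immersion. Section \ref{s:scheme} gives an overview.

\subsection{The $h$-principle in every dimension}

\begin{theorem}[Global $h$-principle]\label{t:global}
Let $M^n$ be a smooth compact manifold, with or without boundary, let $g\in C^\beta(M)$ be a Riemannian metric with $0<\beta\leq1$, and let $m\geq n+1$. Assume
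$$
0<\alpha<\min\left\{\frac14,\frac\beta2\right\}.
$$
Then for every short immersion $u\in C^1(M;\R^m)$ and every $\e>0$ there is an isometric immersion $v\in C^{1,\alpha}(M;\R^m)$ with $\|v-u\|_{C^0}\leq\e$. If $u$ is an embedding, $v$ can be chosen to be an embedding.
\end{theorem}

This improves (F) for every $n\geq3$. Since any embedding becomes short after scaling, we obtain the following consequence.

\begin{corollary}
Let $\alpha<1/4$. A compact manifold $(M^n,g)$ with $g\in C^1$ which embeds smoothly in $\R^m$, $m\geq n+1$, has a $C^{1,\alpha}$ isometric embedding into any ball of $\R^m$. In particular this holds for round spheres and flat tori with $m=n+1$, and for every $M^n$ with $m=2n$.
\end{corollary}

\subsection{The exponent $1/3$ in dimension three}
For $n=3$ the exponent in (F) is $1/5$. Here a single merger per step suffices, and we can go further.

\begin{theorem}[Local $h$-principle, $n=3$]\label{t:three}
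Let $\Omega\subset\R^3$ be a smooth bounded open set. For $M=\overline\Omega$ and $m=4$ the conclusions of Theorem \ref{t:global} hold whenever
$$
0<\alpha<\min\left\{\frac13,\frac\beta2\right\}.
$$
\end{theorem}

\subsection{Connections to earlier work, and what remains open}
Our proofs are self-contained apart from (A), but several of their ingredients are borrowed. Spirals and corrugations come from \cite{Nash,Kuiper}. Mollification at each stage and the quadratic estimate controlling it come from \cite{CDS} (see also \cite{Kallen}). We work mostly with the von K\'arm\'an system, for which convex integration was introduced in \cite{LP}. The passage from this system back to immersions in Section \ref{s:iteration} follows the principle formulated by Inauen and Lewicka \cite{IL}. In Section \ref{s:three} we use the integration by parts of \cite{CHI,Inauen}, and a partition of unity in the space of states similar to the one introduced for the Euler equations in \cite{DS}. To our knowledge, merging primitive metrics and the schedule of Section \ref{s:stage} are new.

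The critical exponent remains unknown. The analogy with Onsager's conjecture suggests $1/3$, while \cite{Gromov,DI} point to $1/2$. We do not reach $1/3$ for $n\geq4$, or on closed three-manifolds, and we obtain nothing beyond $1/3$ in any dimension.

\section{Estimates on convolutions}\label{s:conv}

Fix a smooth background metric $g_*$ on $M$ (the Euclidean one in Theorem \ref{t:three}), with Levi-Civita connection $\nabla$. Set $\|T\|_k=\sum_{j\leq k}\sup|\nabla^jT|$. For $1$-forms we write $\xi\odot\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$ and $\xi^2=\xi\otimes\xi$. Thus $\sym\nabla(f\xi)=df\odot\xi+f\,\sym\nabla\xi$.

For a smooth tensor $T$ and numbers $A>0$, $\lambda\geq1$ we write
$$
T=O(A;\lambda)\qquad\text{if}\qquad \|T\|_k\leq C_kA\lambda^k\quad\text{for all }k\geq0 .
$$
The constants $C_k$ never depend on the parameters called $\ell$, $\delta$, $\lambda$ and $\Lambda$ below. We use the following consequences of the product and chain rules without comment.
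\begin{itemize}
\item If $T=O(A;\lambda)$ and $T'=O(A';\lambda)$, then $T\otimes T'=O(AA';\lambda)$ and $\nabla T=O(A\lambda;\lambda)$.
\item If $df=O(\lambda;\lambda)$, and $\Phi$ and all its derivatives are bounded on the range of $f$, then $\Phi(f)=O(1;\lambda)$.
\end{itemize}

The next lemma is a version of \cite[Lemma 2.1]{CDS} for manifolds with boundary.

\begin{lemma}\label{l:mollify}
For all small $\ell>0$ there are linear operators $S_\ell$, acting on maps $u:M\to\R^m$ and on symmetric $2$-tensors $T$, such that
\begin{gather}
S_\ell T=O(\|T\|_0;\ell^{-1}),\qquad \|S_\ell T-T\|_0\leq C\ell^\beta\|T\|_{C^\beta},\label{e:m1}\\
\|S_\ell u-u\|_k\leq C\ell^{2-k}\|u\|_2\ \ (k=0,1,2),\qquad \nabla^2S_\ell u=O(\|u\|_2;\ell^{-1}),\label{e:m2}\\
(S_\ell u)^\sharp e-S_\ell(u^\sharp e)=O(\ell^2\|u\|_2^2;\ell^{-1}).\label{e:m3}
\end{gather}
\end{lemma}

\begin{proof}
Take a finite atlas of balls and half-balls in $\{x_n\geq0\}$ and a subordinate partition of unity $\chi_i$. Choose a kernel $\varphi\in C_c^\infty(\{x_n<0\})$, not of one sign, with $\int\varphi=1$ and $\int x\varphi=0$. Let $T_i$ be the componentwise convolution of $T$ with $\varphi_\ell=\ell^{-n}\varphi(\cdot/\ell)$ in the $i$-th chart. It is defined near $\supp\chi_i$ for small $\ell$. Set $S_\ell T=\sum\chi_iT_i$, and likewise for maps.

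The bounds \eqref{e:m1} and \eqref{e:m2} hold for each $T_i$ and $u_i$ by Taylor's formula, hence for the sums. They also give $u_i-u_j=O(\ell^2\|u\|_2;\ell^{-1})$ on overlaps. Now
\begin{align*}
dS_\ell u&=\sum_i\chi_i\,du_i+\sum_{i,j}\chi_j(u_i-u_j)\,d\chi_i,\\
\Big(\sum_i\chi_i\,du_i\Big)\cdot\Big(\sum_j\chi_j\,du_j\Big)&=\sum_i\chi_i\,u_i^\sharp e-\frac12\sum_{i,j}\chi_i\chi_j(u_i-u_j)^\sharp e .
\end{align*}
So for \eqref{e:m3} it suffices to estimate $u_i^\sharp e-(u^\sharp e)_i$. Its components are sums of terms $(f*\varphi_\ell)(f'*\varphi_\ell)-(ff')*\varphi_\ell$, where $f,f'$ are first derivatives of $u$. Such a term does not change if we subtract from $f$ and $f'$ their values at a point $x_0$. After this subtraction $|f|,|f'|\leq C\ell\|u\|_2$ within distance $C\ell$ of $x_0$. Hence the $k$-th derivatives of the term at $x_0$ are bounded by $C_k\ell^{2-k}\|u\|_2^2$.
\end{proof}

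\section{$h$-principle: The general scheme}\label{s:scheme}

This section is informal and is not used in the proofs. As usual, the isometry is the limit of a sequence of \emph{stages}. Suppose that the metric error of $u$ is $\delta D$ with $\delta$ small. Perturb $u$ by a normal field $\delta^{1/2}\phi$ and by a tangential field of order $\delta$, represented by a $1$-form $w$. To leading order the error is removed if
\begin{equation}\label{e:vk}
\phi^\sharp e-2\phi\cdot H+\sym\nabla w=D,\qquad H=\delta^{-1/2}\nabla^2u .
\end{equation}
A stage yields the exponent $\alpha$ if it solves \eqref{e:vk} up to an error $\kappa^2$, while second derivatives grow by a factor $\kappa^{1-1/\alpha}$.

By means of Nash's spirals, a positive definite $D$ can be written, up to a small error, as $\sum_{i=1}^Nd\psi_i^2$ with scalar functions $\psi_i$. We call these functions a \emph{batch}. They are auxiliary objects and are not added to $u$. Given two of them and a small number $h$, put
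$$
\psi=\psi_1+\sqrt2\,h\sin(\psi_2/h).
$$
Then, for an explicit $w$,
\begin{equation}\label{e:model}
d\psi_1^2+d\psi_2^2=d\psi^2+\sym\nabla w+2\sqrt2\,h\sin\frac{\psi_2}h\,\nabla^2\psi_1+\frac h2\sin\frac{2\psi_2}h\,\nabla^2\psi_2 .
\end{equation}
Our \emph{step} is this merger of two functions into one. The error in \eqref{e:model} involves only the two functions being merged, so disjoint pairs do not interact. Merging along a balanced binary tree therefore reduces the number of consecutive steps from $N$ to about $\log_2N$.

To remove the dependence on $N$ altogether we let the batches overlap in time. They are created at a geometric sequence of frequencies, and each absorbs the errors made at its own frequency. To each function we attach an interval on the logarithmic frequency scale. Its left end records the size of the gradient and its right end the size of the Hessian. Roughly speaking, a merger multiplies the length of such an interval by $1/(1-2\alpha)$, while a round of mergers halves the number of functions. If
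$$
\frac1{1-2\alpha}<2,\qquad\text{that is,}\qquad\alpha<\frac14,
$$
the halving wins. A long run of consecutive batches can then be merged into one function whose interval is barely longer than the run itself. Only these functions are passed on to $\phi$. The dimension affects the length of the run, and hence the constants, but not the exponent.

\section{$h$-principle: Construction step}\label{s:step}

In this section and the next we fix $\sigma\in\,]0,1/4[$ and set
$$
G=\frac1{1-2\sigma}\in\,]1,2[.
$$
Given parameters $\ell\leq1\leq\Lambda$, define for $t\geq0$
$$
\lambda_t=\ell^{-1}\Lambda^t,\qquad a_t=\Lambda^{-\sigma t}.
$$

\begin{definition}\label{d:type}
Let $0\leq x<y$. A smooth map $\psi:M\to\R^d$ is \emph{of type} $[x,y]$ if
$$
\|d\psi\|_0\leq Ca_x\qquad\text{and}\qquad\nabla^2\psi=O(a_y\lambda_y;\lambda_y),
$$
with $C$ independent of $\ell$ and $\Lambda$. A symmetric $2$-tensor $\E$ is an \emph{error of level} $t$ if $\E=O(a_t^2;\lambda_t)$.
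\end{definition}

A map of type $[x,y]$ satisfies $d\psi=O(a_x;\lambda_y)$. Since $a_t$ decreases and $a_t\lambda_t$ increases with $t$, it is also of type $[x,y']$ for every $y'\geq y$.

A \emph{profile} is a map $\Gamma:M\times\R\to\R^d$ such that $\Gamma(p,s)$ is a trigonometric polynomial in $s$ of degree at most $m$, with coefficients $O(1;\ell^{-1})$, and
\begin{equation}\label{e:profile}
\frac1{2\pi}\int_0^{2\pi}|\partial_s\Gamma(p,s)|^2\,ds=1\qquad\text{for all }p\in M .
\end{equation}
The basic example is $\sqrt2\sin s$, with $d=1$.

\begin{proposition}[Construction step]\label{p:step}
Let $\phi:M\to\R^d$ be of type $[x',y]$ and let $\psi:M\to\R$ be of type $[x,y]$, where $x'\leq x<y$. Let $\Gamma$ be an $\R^d$-valued profile. Let $t$ be the least integer with $t\geq x+(1-\sigma)G(y-x)$, and set
$$
y'=x+G(y-x)+2,\qquad h=\frac{a_x}{\lambda_t},\qquad \phi'=\phi+h\,\Gamma\Big(\cdot,\frac\psi h\Big).
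$$
Then $y<t\leq y'$, the map $\phi'$ is of type $[x',y']$, and
\begin{equation}\label{e:merge}
\phi^\sharp e+d\psi^2=(\phi')^\sharp e+\sym\nabla w+\E,
\end{equation}
where $\E$ is an error of level $t$. Moreover
\begin{equation}\label{e:small}
\phi'-\phi=O(h;\lambda_t),\qquad w=O(h;\lambda_t),\qquad h\leq\ell a_t^2 .
\end{equation}
\end{proposition}

We call this operation a \emph{merger of level} $t$, with \emph{carrier} $\phi$ and \emph{passenger} $\psi$.

\begin{proof}
{\bf Step 1. Exponents.} Since $(1-\sigma)G>1$, we have $t>y$. By the minimality of $t$,
$$
t-x\leq(1-\sigma)G(y-x)+1\leq(1-\sigma)(y'-x).
$$
Hence $t\leq y'$ and
\begin{equation}\label{e:exp1}
a_x\lambda_t\leq a_{y'}\lambda_{y'} .
\end{equation}
The lower bound on $t$ can be written as $(1-2\sigma)t\geq(1-\sigma)y-\sigma x$. Therefore
\begin{equation}\label{e:exp2}
\frac h\ell\leq h\,a_y\lambda_y=\Lambda^{-\sigma x+(1-\sigma)y-t}\leq a_t^2 .
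\end{equation}

{\bf Step 2. The identity.} By \eqref{e:profile}, the function
$$
Q(p,s)=\int_0^s\big(|\partial_s\Gamma(p,s')|^2-1\big)\,ds'
$$
is a trigonometric polynomial in $s$, with coefficients $O(1;\ell^{-1})$. Below, $\Gamma$, $Q$ and their derivatives are evaluated at $s=\psi/h$, and $d_p$ denotes the differential at fixed $s$. Put
$$
w=-h\,(2\,\Gamma\cdot d\phi+Q\,d\psi).
$$
From $d\phi'=d\phi+\partial_s\Gamma\,d\psi+h\,d_p\Gamma$ we get
\begin{align*}
(\phi')^\sharp e={}&\phi^\sharp e+2(\partial_s\Gamma\cdot d\phi)\odot d\psi+|\partial_s\Gamma|^2d\psi^2+2h\,\sym(d_p\Gamma\cdot d\phi)\\
&+2h(\partial_s\Gamma\cdot d_p\Gamma)\odot d\psi+h^2\,d_p\Gamma\cdot d_p\Gamma,\\
-\sym\nabla w={}&2(\partial_s\Gamma\cdot d\phi)\odot d\psi+(|\partial_s\Gamma|^2-1)\,d\psi^2+2h\,\sym(d_p\Gamma\cdot d\phi)\\
&+h\,d_pQ\odot d\psi+2h\,\Gamma\cdot\nabla^2\phi+hQ\,\nabla^2\psi .
\end{align*}
Subtracting, we obtain \eqref{e:merge} with
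$$
\E=h\big(2\,\Gamma\cdot\nabla^2\phi+Q\,\nabla^2\psi\big)+h\big(d_pQ-2\,\partial_s\Gamma\cdot d_p\Gamma\big)\odot d\psi-h^2\,d_p\Gamma\cdot d_p\Gamma .
$$

{\bf Step 3. Estimates.} We have $d(\psi/h)=O(\lambda_t;\lambda_t)$, because $t>y$. Thus $\Gamma,\partial_s\Gamma,Q$ are $O(1;\lambda_t)$, while $d_p\Gamma,d_pQ$ are $O(\ell^{-1};\lambda_t)$. Also $d\phi,d\psi=O(1;\lambda_t)$. Together with \eqref{e:exp2} this gives \eqref{e:small} and
$$
\E=O\big(h\,a_y\lambda_y+h/\ell+h^2/\ell^2;\lambda_t\big)=O(a_t^2;\lambda_t).
$$
Finally, $d(\phi'-\phi)=O(a_x;\lambda_t)$ and $\nabla^2(\phi'-\phi)=O(a_x\lambda_t;\lambda_t)$. By \eqref{e:exp1} and $a_x\leq a_{x'}$, the map $\phi'$ is of type $[x',y']$.
\end{proof}

\section{$h$-principle: Stage}\label{s:stage}

The data of a stage are a number $\ell\in\,]0,1]$, a symmetric $2$-tensor $E$, an $\R^m$-valued symmetric $2$-tensor $H$, and a field $P$ of orthogonal projections of $\R^m$ of rank $m-n$. They are assumed to satisfy
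\begin{equation}\label{e:data}
E=O(1;\ell^{-1}),\qquad H=O(\ell^{-1};\ell^{-1}),\qquad P=O(1;\ell^{-1}).
\end{equation}

\begin{proposition}[Linearized stage]\label{p:stage}
Let $0<\alpha<1/4$ and $\kappa_0>0$. There exist $\kappa\in\,]0,\kappa_0]$, a constant $C$ and a smooth symmetric $2$-tensor $\Sigma$, depending only on $M,m,\alpha,\kappa_0$ and the constants in \eqref{e:data}, with the following property. For all data satisfying \eqref{e:data} there are a smooth map $\phi:M\to\R^m$ with $P\phi=\phi$ and a smooth $1$-form $w$ such that
\begin{align}
\big\|\Sigma+E-(\phi^\sharp e-2\phi\cdot H+\sym\nabla w)\big\|_0&\leq\tfrac14\kappa^2,\label{e:s1}\\
\|\phi\|_2&\leq\tfrac14\kappa^{1-1/\alpha}\ell^{-1},\label{e:s2}\\
\|\phi\|_k+\|w\|_k&\leq C\ell^{1-k}\qquad(k=0,1,2).\label{e:s3}
\end{align}
\end{proposition}

We use the notation of Section \ref{s:step}, with a fixed $\sigma\in\,]\alpha,1/4[$.

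\subsection{Decomposing an error into a batch}

\begin{lemma}\label{l:batch}
There is $N=N(M)$ with the following property. Let $\E$ be an error of level $j$. Then there are a constant $R$, depending only on $M$ and the constants in the bound for $\E$, functions $\psi_1,\dots,\psi_N$ of type $[j,j+2]$, and an error $\E'$ of level $j+1$, such that
\begin{equation}\label{e:batch}
R\,a_j^2g_*+\E=\sum_{i=1}^Nd\psi_i^2+\E' .
\end{equation}
\end{lemma}

\begin{proof}
At any point, $g_*$ is a sum of $n(n+1)/2$ squares of covectors, such that these squares form a basis of the symmetric $2$-tensors (cf.\ \cite[Lemma 5.2]{CDS}). Indeed, the squares of $e_k$ and $e_k+e_l$, $k<l$, form such a basis, and their sum can be mapped to $g_*$ by a linear change of variables. Extend the covectors to differentials of smooth functions on $M$ and use a partition of unity consisting of squares. We obtain finitely many smooth functions $\theta_i,\chi_i$ and smooth fibrewise linear maps $L_i$, defined near $\supp\chi_i$, such that
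$$
T=\sum_i\chi_i^2L_i(T)\,d\theta_i^2\quad\text{for every symmetric }T,\qquad L_i(g_*)\geq\tfrac12 .
$$
If $R$ is large, $L_i(Rg_*+a_j^{-2}\E)\geq1$. Hence $Ra_j^2g_*+\E=\sum b_i^2\,d\theta_i^2$ with
$$
b_i=a_j\chi_i\,L_i(Rg_*+a_j^{-2}\E)^{1/2}=O(a_j;\lambda_j).
$$
For each $i$ take the two functions $\lambda_{j+1}^{-1}b_i\cos(\lambda_{j+1}\theta_i)$ and $\lambda_{j+1}^{-1}b_i\sin(\lambda_{j+1}\theta_i)$. They are $O(a_j\lambda_{j+1}^{-1};\lambda_{j+1})$. Since $a_j\lambda_{j+1}\leq a_{j+2}\lambda_{j+2}$, they are of type $[j,j+2]$. The squares of their differentials add up to $b_i^2d\theta_i^2+\lambda_{j+1}^{-2}db_i^2$. The last term is $O(a_j^2\Lambda^{-2};\lambda_j)$, which is an error of level $j+1$.
\end{proof}

\subsection{The schedule}
We now forget the functions and keep only their types. Proposition \ref{p:step} allows the operation
\begin{equation}\label{e:rule}
[x',y_1],\ [x,y_2]\quad\longmapsto\quad\big[x',\,x+G(\max\{y_1,y_2\}-x)+2\big]\qquad(x'\leq x).
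\end{equation}
This rule commutes with translations, and right ends never decrease under it. For an integer $\Delta\geq1$, take $N$ copies of each of the intervals $[j,j+2]$, $0\leq j<\Delta$. Let $Y(\Delta)$ be the least $y$ such that they can be reduced to the single interval $[0,y]$ by repeated use of \eqref{e:rule}. There are finitely many ways to carry out the reduction, so $Y(\Delta)$ is well defined, and $Y(\Delta)>\Delta$.

\begin{lemma}\label{l:schedule}
$Y(\Delta)/\Delta\to1$ as $\Delta\to\infty$.
\end{lemma}

\begin{proof}
Put $X(\Delta)=Y(\Delta)-\Delta>0$ and let $\Delta=\Delta_1+\Delta_2$ with $\Delta_1,\Delta_2\geq1$. Reduce the intervals with $j<\Delta_1$ to $[0,Y(\Delta_1)]$ and the others to $[\Delta_1,\Delta_1+Y(\Delta_2)]$. One more use of \eqref{e:rule} gives
\begin{equation}\label{e:rec}
X(\Delta)\leq G\max\{X(\Delta_1),\,\Delta_2+X(\Delta_2)\}-\Delta_2+2 .
\end{equation}

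We first show that $X(\Delta)\leq C\Delta$. Since $G<2$, there are $\vartheta<1$ and $\Delta_0\geq2$ with $G(\Delta+1)/2\leq\vartheta\Delta$ for $\Delta\geq\Delta_0$. Choose $C\geq3/(1-\vartheta)$ so that the claim holds for $\Delta<\Delta_0$. For $\Delta\geq\Delta_0$, use \eqref{e:rec} with $|\Delta_1-\Delta_2|\leq1$ and induction:
$$
X(\Delta)\leq(C+1)\vartheta\Delta+2\leq C\Delta .
$$

Thus $r=\limsup X(\Delta)/\Delta$ is finite. Suppose that $r>0$, and split $\Delta$ so that
$$
\frac{\Delta_1}\Delta\to\frac{1+r}{1+2r},\qquad\frac{\Delta_2}\Delta\to\frac r{1+2r}.
$$
After division by $\Delta$, both entries of the maximum in \eqref{e:rec} have upper limit at most $r(1+r)/(1+2r)$. Consequently
$$
r\leq\frac{Gr(1+r)-r}{1+2r}=r\,\frac{(G-1)+Gr}{1+2r}<r,
$$
again because $G<2$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{p:stage}}

{\bf Step 1. Choice of the schedule.} Since $G-1<1$, Lemma \ref{l:schedule} provides $\Delta$ such that $Y=Y(\Delta)$ satisfies
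\begin{equation}\label{e:period}
GY+2\leq Y+\Delta .
\end{equation}
Since $\sigma(1/\alpha-1)>1-\sigma$, we can then fix a multiple $J=I\Delta$ of $\Delta$ so large that
\begin{equation}\label{e:J}
(1-\sigma)(J+Y)<(\sigma J-1)(1/\alpha-1).
\end{equation}
In particular $\sigma J>1$. We shall perform the following operations.
\begin{itemize}
\item[(a)] For $0\leq j<J$, create the $j$-th batch by applying Lemma \ref{l:batch} to the sum of all errors of level $j$. Call the resulting constant $R_j$. The tensor $E$ is the only error of level $0$.
\item[(b)] For $0\leq i<I$, merge the functions of the batches $i\Delta\leq j<(i+1)\Delta$ into one function $\Psi_i$ of type $[i\Delta,i\Delta+Y]$. Here we follow the reduction that defines $Y$, with the profile $\sqrt2\sin s$.
\item[(c)] Starting from $\phi_0=0$, let $\phi_{i+1}:M\to\R^m$ be the result of merging the carrier $\phi_i$ with the passenger $\Psi_i$. Here we use the profile
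$$
\Gamma(p,s)=\sqrt{\frac2{m-n}}\ \sum_{k=1}^m\frac{\sin ks}k\,P(p)e_k .
$$
\end{itemize}
The last profile satisfies \eqref{e:profile} because $\sum_k|Pe_k|^2=m-n$, and it guarantees $P\phi_i=\phi_i$. No global normal vector field is needed.

In (c) we regard $\phi_i$ as a map of type $[0,i\Delta+Y]$. This is legitimate by induction: Proposition \ref{p:step} shows that $\phi_{i+1}$ is of type $[0,i\Delta+GY+2]$, and \eqref{e:period} applies. If this merger has level $t$, then $2(\phi_{i+1}-\phi_i)\cdot H$ is an error of level $t$, by \eqref{e:data} and \eqref{e:small}. We add it to the error of the merger, so that \eqref{e:merge} becomes
\begin{equation}\label{e:real}
\phi_i^\sharp e-2\phi_i\cdot H+d\Psi_i^2=\phi_{i+1}^\sharp e-2\phi_{i+1}\cdot H+\sym\nabla w+\E .
\end{equation}

{\bf Step 2. The order of the operations.} We must check that (a)--(c) are not circular. All types and levels are determined in advance by the schedule. Consider a merger of level $t$, whose inputs have right ends at most $y<t$. An input other than $\phi_0$ is of one of two kinds. Either it belongs to a batch $j$, and then $j+2\leq y<t$. Or it is the output of a merger of level $t_0$, and then $t_0\leq y<t$ by Proposition \ref{p:step}. On the other hand, the errors of level $j\geq1$ come only from batch $j-1$ and from mergers of level $j$.

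We may therefore proceed by induction on $t=0,1,2,\dots$. At time $t$ we first perform all mergers of level $t$, and then create batch $t$ if $t<J$. The number of operations is finite and does not depend on $\ell$ or $\Lambda$. Hence neither do the numbers $R_j$, nor any of the constants in the estimates.

{\bf Step 3. Conclusion.} Set $\phi=\phi_I$ and $\Sigma=\sum_{j<J}R_ja_j^2g_*$. Let $w$ be the sum of the $1$-forms produced by all mergers. Add up the identities \eqref{e:batch} from (a), \eqref{e:merge} from (b) and \eqref{e:real} from (c). Each auxiliary function appears once on each side. So does each error of level less than $J$, except $E$. What remains is
$$
\Sigma+E=\phi^\sharp e-2\phi\cdot H+\sym\nabla w+(\text{errors of level at least }J).
$$
Thus the left-hand side of \eqref{e:s1} is at most $C\Lambda^{-2\sigma J}$. The type of $\phi_I$ and \eqref{e:small} give
$$
\|\phi\|_2\leq C\ell^{-1}\Lambda^{(1-\sigma)(J+Y)}.
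$$
Put $\kappa=\Lambda^{1-\sigma J}$. By \eqref{e:J}, we can fix $\Lambda$ so large that $\kappa\leq\kappa_0$ and that \eqref{e:s1} and \eqref{e:s2} hold. With $\Lambda$ fixed, \eqref{e:s3} follows from \eqref{e:small}.\qed

\section{$h$-principle: Stage in dimension three}\label{s:three}

In this section $M=\overline\Omega\subset\R^3$, the function $\phi$ is scalar, and $H$ is a real-valued symmetric $2$-tensor. We identify tensors with matrices.

\begin{proposition}[Linearized stage, $n=3$]\label{p:stage3}
Let $0<\alpha<1/3$ and $\kappa_0>0$. There exist $\kappa\in\,]0,\kappa_0]$, a constant $C$ and a constant symmetric matrix $\Sigma$ with the following property. For all $\ell\leq1$ and all $E,H$ satisfying \eqref{e:data}, there are a smooth function $\phi$ and a smooth $1$-form $w$ satisfying \eqref{e:s1}--\eqref{e:s3}. Here $\kappa,C,\Sigma$ depend only on $\Omega,\alpha,\kappa_0$ and the constants in \eqref{e:data}.
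\end{proposition}

The proof iterates the following step, which preserves the class of errors that are two-dimensional to leading order.

\begin{lemma}\label{l:step3}
Let $\lambda\geq1$ and $\nu=\Lambda^3\lambda$. Let $B,F,H$ be symmetric tensors with
$$
B=O(1;\lambda),\qquad F=O(\Lambda^{-2};\lambda),\qquad H=O(\Lambda\lambda;\lambda).
$$
Assume that the third row of $B$ vanishes and that $B\geq dx_1^2+dx_2^2$. If $\Lambda$ is large enough, depending only on the constants in these bounds, there are $\phi=O(\nu^{-1};\nu)$ and $w=O(\lambda^{-1};\nu)$ such that
\begin{equation}\label{e:step3}
B+F=d\phi^2-2\phi H+\sym\nabla w+\Lambda^{-2}(B'+F').
\end{equation}
Here $B'=O(1;\nu)$ has vanishing first row and $F'=O(\Lambda^{-2};\nu)$.
\end{lemma}

\subsection{A partition of unity reproducing linear functions}

\begin{lemma}\label{l:rho}
There is $\rho\in C_c^\infty(]-2,2[^3)$ such that, for all $z\in\R^3$,
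$$
\sum_{k\in\Z^3}\rho(z-k)^2=1,\qquad\sum_{k\in\Z^3}k\,\rho(z-k)^2=z .
$$
\end{lemma}

\begin{proof}
By taking products it suffices to treat one variable. Let $\chi\in C_c^\infty(]-2,2[)$ be positive on $[-1,1]$, and put $Z(z,\tau)=\sum_k\chi(z-k)^2e^{\tau(z-k)}$. This function is $1$-periodic in $z$, satisfies $\partial_\tau^2Z>0$, and tends to $\infty$ as $\tau\to\pm\infty$. Its minimum point $\tau(z)$ is therefore smooth and $1$-periodic. Set
$$
\rho(z)=\chi(z)\,e^{\tau(z)z/2}\,Z(z,\tau(z))^{-1/2}.
$$
Then $\sum_k\rho(z-k)^2=1$ and $\sum_k(z-k)\rho(z-k)^2=\partial_\tau Z/Z=0$.
\end{proof}

\subsection{Proof of Lemma \ref{l:step3}}
Put $\mu=\Lambda\lambda$, so that $\lambda/\mu=\Lambda^{-1}$ and $\mu/\nu=\Lambda^{-2}$. Write $T\equiv T'$ if $T-T'=\sym\nabla w$ with $w=O(\lambda^{-1};\nu)$. Let $\mathcal B$ be the class of symmetric tensors which are $O(\Lambda^{-2};\nu)$ and have vanishing first row. We shall repeatedly integrate by parts as in \cite{CHI}. For a number $\omega\neq0$, a real function $\theta$ and a complex $1$-form $\xi$,
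\begin{equation}\label{e:ibp}
e^{i\omega\theta}\,d\theta\odot\xi=\sym\nabla\Big(\frac{e^{i\omega\theta}}{i\omega}\,\xi\Big)-\frac{e^{i\omega\theta}}{i\omega}\,\sym\nabla\xi .
\end{equation}
Real parts are taken at the end.

\medskip
{\bf Step 1. Merging.} Completing the square, we write
$$
B=A\,(dx_1+p\,dx_2)^2+Aq^2dx_2^2,
$$
where $A\geq1$, $Aq^2\geq1$, $q>0$, and $A,p,q=O(1;\lambda)$. Let
$$
f=\sqrt2\,\mu^{-1}\sin\mu x_2,\qquad f'=\sqrt2\cos\mu x_2,\qquad\eta=dx_1+(p+qf')\,dx_2 .
$$
Then
\begin{equation}\label{e:eta}
A\eta^2-B=2Aqf'\,dx_1\odot dx_2+\big(2Apqf'+Aq^2\cos2\mu x_2\big)\,dx_2^2 .
\end{equation}
The last term is a sum of terms $e^{i\omega x_2}c\,dx_2^2$ with $|\omega|\in\{\mu,2\mu\}$ and $c=O(1;\lambda)$. Applying \eqref{e:ibp} twice,
$$
e^{i\omega x_2}c\,dx_2^2\equiv(i\omega)^{-2}e^{i\omega x_2}\nabla^2c=O(\Lambda^{-2};\mu).
$$
For the first term in \eqref{e:eta}, put $\zeta=-2f\,d(Aq)=O(\Lambda^{-1};\mu)$. Subtracting $\sym\nabla(2Aqf\,dx_1)$, we find
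$$
2Aqf'\,dx_1\odot dx_2\equiv\zeta\odot dx_1=\zeta\odot\eta+2(pf+qff')\,d(Aq)\odot dx_2 .
$$
Since $ff'=\mu^{-1}\sin2\mu x_2$, the last term is a sum of terms $e^{i\omega x_2}dx_2\odot\xi$ with $|\omega|\in\{\mu,2\mu\}$ and $\xi=O(\Lambda^{-1};\lambda)$. By \eqref{e:ibp} it is equivalent to $O(\Lambda^{-2};\mu)$. As $\zeta^2$ and $F$ are also $O(\Lambda^{-2};\mu)$, we conclude that $B+F\equiv D$, where
\begin{equation}\label{e:D}
D=A\Big(\eta-\frac\zeta{2A}\Big)^2+O(\Lambda^{-2};\mu).
\end{equation}

Let $\tilde A=D_{11}$, which is at least $1/2$ for large $\Lambda$, and let $\tilde\eta=\tilde A^{-1}\sum_jD_{1j}\,dx_j$. Then $\tilde\eta(\partial_1)=1$ and $\tilde\eta=\eta+O(\Lambda^{-1};\mu)$. The Schur complement $D-\tilde A\tilde\eta^2$ has vanishing first row. It is a smooth function of the matrix $D$ on $\{D_{11}>0\}$, and this function vanishes on matrices of rank one. So \eqref{e:D} yields
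\begin{equation}\label{e:schur}
D-\tilde A\tilde\eta^2\in\mathcal B .
\end{equation}

\medskip
{\bf Step 2. Choice of the phases.} The form $\tilde\eta$ need not be a multiple of an exact form, so we represent it as an average of exact ones. Write
$$
\tilde\eta=dx_1+\pi_1\,dx_2+\pi_2\,dx_3+\pi_3\,df,\qquad\text{with }\pi_3=q .
$$
Then $\pi=(p,0,q)+O(\Lambda^{-1};\mu)$. Hence $\pi$ is bounded and $d(\Lambda\pi)=O(\mu;\mu)$. For $k\in\Z^3$ define
$$
b_k=\tilde A^{1/2}\rho(\Lambda\pi-k),\qquad\theta_k=x_1+\Lambda^{-1}(k_1x_2+k_2x_3+k_3f).
$$
Only indices with $|k|\leq C\Lambda$ occur. Uniformly in $k$ we have $b_k=O(1;\mu)$ and $d\theta_k=O(1;\mu)$, and on the support of $b_k$ we have $d\theta_k-\tilde\eta=O(\Lambda^{-1};\mu)$. At most $64$ of these supports contain any given point, so the sums below obey the same estimates as their terms.

By Lemma \ref{l:rho}, $\sum b_k^2=\tilde A$ and $\sum b_k^2\,d\theta_k=\tilde A\tilde\eta$. Since $\partial_1\theta_k=1$, it follows that
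\begin{equation}\label{e:var}
\sum_kb_k^2\,d\theta_k^2-\tilde A\tilde\eta^2=\sum_kb_k^2\,(d\theta_k-\tilde\eta)^2\in\mathcal B .
\end{equation}

\medskip
{\bf Step 3. Corrugation.} Label the classes of $\Z^3$ modulo $4\Z^3$ by $1,\dots,64$, and let $c_k$ be the label of $k$. If $k\neq l$ and the supports of $b_k$ and $b_l$ meet, then $|k-l|_\infty\leq3$ and so $c_k\neq c_l$. Define
$$
\phi=\sum_k\frac{\sqrt2\,b_k}{c_k\nu}\sin(c_k\nu\theta_k)=O(\nu^{-1};\nu).
$$
Then
$$
d\phi=\sum_{k,\pm}e^{\pm ic_k\nu\theta_k}\,\xi_k^\pm,\qquad\xi_k^\pm=\frac1{\sqrt2}\Big(b_k\,d\theta_k\mp\frac{i\,db_k}{c_k\nu}\Big).
$$
In $d\phi^2$, the products of $\xi_k^+$ with $\xi_k^-$ contribute
$$
\sum_k\big(b_k^2\,d\theta_k^2+(c_k\nu)^{-2}db_k^2\big)=\sum_kb_k^2\,d\theta_k^2+O(\Lambda^{-4};\mu).
$$
Every other term of $d\phi^2-2\phi H$ has the form $e^{ij\nu\theta}T$. Here $j$ is an integer with $0<|j|\leq128$, the phase satisfies $\partial_1\theta=1$ and $d\theta=O(1;\mu)$, and
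\begin{equation}\label{e:T}
T=d\theta\odot\xi+O(\Lambda^{-2};\mu),\qquad\xi=O(1;\mu).
\end{equation}
Indeed, for the terms of $\phi H$ we have $\theta=\theta_k$ and $T=O(\Lambda\lambda/\nu;\mu)=O(\Lambda^{-2};\mu)$. For $T=\xi_k^\pm\odot\xi_l^\pm$, with independent signs, we have $j=\pm c_k\pm c_l\neq0$ and $\theta=(\pm c_k\theta_k\pm c_l\theta_l)/j$. As $|k-l|_\infty\leq3$, both $d\theta_k$ and $d\theta_l$ equal $d\theta+O(\Lambda^{-1};\mu)$. So each of the two factors of $T$ is an $O(1;\mu)$ multiple of $d\theta$ plus $O(\Lambda^{-1};\mu)$, which gives \eqref{e:T}.

By \eqref{e:ibp} and \eqref{e:T}, $e^{ij\nu\theta}T\equiv e^{ij\nu\theta}T_1$ with $T_1=O(\Lambda^{-2};\mu)$. Since $\partial_1\theta=1$, we can write $T_1=d\theta\odot\xi_1+T_2$, where $T_2$ has vanishing first row and $\xi_1,T_2=O(\Lambda^{-2};\mu)$. A second use of \eqref{e:ibp} gives
$$
e^{ij\nu\theta}T\equiv e^{ij\nu\theta}T_2+O(\Lambda^{-4};\nu).
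$$
These operations do not enlarge supports. Summing over all terms,
$$
d\phi^2-2\phi H\equiv\sum_kb_k^2\,d\theta_k^2+(\text{an element of }\mathcal B)+O(\Lambda^{-4};\nu).
$$
Together with $B+F\equiv D$, \eqref{e:schur} and \eqref{e:var}, this proves \eqref{e:step3}.\qed

\subsection{Proof of Proposition \ref{p:stage3}}
Since $1/\alpha-1>2$, we can fix an integer $J$ with
\begin{equation}\label{e:J3}
2J+2<(J-2)(1/\alpha-1).
\end{equation}
In this proof let $a_j=\Lambda^{1-j}$ and $\lambda_j=\ell^{-1}\Lambda^{3j}$. For $j=0,\dots,J$ we construct $\phi_j$, $w_j$ and constant matrices $\Sigma_j$ such that
\begin{equation}\label{e:ind3}
\Sigma_j+E=d\phi_j^2-2\phi_jH+\sym\nabla w_j+a_j^2(B_j+F_j).
\end{equation}
Here some row of $B_j$, with index $i_j$, vanishes identically, and
$$
B_j=O(1;\lambda_j),\qquad F_j=O(\Lambda^{-2};\lambda_j),\qquad\nabla^2\phi_j=O(\Lambda a_j\lambda_j;\lambda_j).
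$$
For $j=0$ take $F_0=\Lambda^{-2}E$ and let everything else be zero.

Given \eqref{e:ind3}, let $\Pi_j=\sum_{i\neq i_j}dx_i^2$. Choose $R_j$, depending only on the constants in the bound for $B_j$, so that $B_j+R_j\Pi_j\geq\Pi_j$. After permuting the coordinates, apply Lemma \ref{l:step3} with $\lambda=\lambda_j$ to $B_j+R_j\Pi_j$, $F_j$ and
$$
H_j=a_j^{-1}(H+\nabla^2\phi_j)=O(\Lambda\lambda_j;\lambda_j).
$$
With the resulting $\phi,w,B',F'$, set $B_{j+1}=B'$, $F_{j+1}=F'$ and
$$
\phi_{j+1}=\phi_j+a_j\phi,\qquad w_{j+1}=w_j+a_j^2w-2a_j\phi\,d\phi_j,\qquad\Sigma_{j+1}=\Sigma_j+a_j^2R_j\Pi_j .
$$
Then \eqref{e:ind3} holds for $j+1$, because
$$
d\phi_{j+1}^2-2\phi_{j+1}H=d\phi_j^2-2\phi_jH+a_j^2(d\phi^2-2\phi H_j)+2a_j\,\sym\nabla(\phi\,d\phi_j).
$$
The bound on $\nabla^2\phi_{j+1}$ follows from $a_j\phi=O(a_j\lambda_{j+1}^{-1};\lambda_{j+1})$ and $a_j=\Lambda a_{j+1}$.

For $j=J$ the last term of \eqref{e:ind3} is bounded by $C\Lambda^{2-2J}$, and $\|\phi_J\|_2\leq C\ell^{-1}\Lambda^{2J+2}$, with $C$ independent of $\Lambda$. Take $\Sigma=\Sigma_J$ and $\kappa=\Lambda^{2-J}$. By \eqref{e:J3}, for $\Lambda$ large we have $\kappa\leq\kappa_0$, and $\phi_J,w_J$ satisfy \eqref{e:s1} and \eqref{e:s2}. With $\Lambda$ fixed, every increment of $\phi_j$ and $w_j$ is $O(\ell;\ell^{-1})$, which gives \eqref{e:s3}.\qed

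\section{$h$-principle: Iteration}\label{s:iteration}

Fix $\gamma\geq1$ with $\gamma^{-1}g_*\leq g\leq\gamma g_*$.

\subsection{From the linearized stage to immersions}

\begin{proposition}[Stage]\label{p:nonlinear}
Let $M,g,m,\alpha$ be as in Theorem \ref{t:global} or in Theorem \ref{t:three}. There are $\kappa\in\,]0,1/2]$, positive constants $\delta_*,c,C$ and a smooth symmetric $2$-tensor $\Sigma'$ with the following property. Let $u\in C^2(M;\R^m)$ and $\delta,\ell>0$ satisfy
\begin{equation}\label{e:hyp}
\|g-\delta\Sigma'-u^\sharp e\|_0\leq\delta,\qquad\|u\|_2\leq\frac{\delta^{1/2}}\ell,\qquad\delta\leq\delta_*,\qquad\ell^\beta\leq c\,\delta .
\end{equation}
Then there is a smooth map $v$ which satisfies \eqref{e:hyp} with $\kappa^2\delta$ and $\kappa^{1/\alpha}\ell$ in place of $\delta$ and $\ell$, and
\begin{equation}\label{e:incr}
\|v-u\|_k\leq C\delta^{1/2}\ell^{1-k}\qquad(k=0,1,2).
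\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1. Mollification.} Let $\Sigma'$ be any smooth tensor for the moment, and assume \eqref{e:hyp} with $\delta_*$ and $c$ small. Put $\tilde u=S_\ell u$ and
$$
E=\delta^{-1}\big(S_\ell(g-\delta\Sigma')-\tilde u^\sharp e\big),\qquad H=\delta^{-1/2}\nabla^2\tilde u .
$$
By \eqref{e:m2}, $\|\tilde u-u\|_k\leq C\delta^{1/2}\ell^{1-k}$ for $k\leq2$. In particular $\|\tilde u\|_2\leq C_0\delta^{1/2}/\ell$, where $C_0$ depends only on $M$ and $m$. If $\delta_*$ is small in terms of $\gamma$ and $\Sigma'$, then
$$
(2\gamma)^{-1}g_*\leq\tilde u^\sharp e\leq2\gamma g_*,
$$
and $d\tilde u=O(1;\ell^{-1})$. Let $P$ be the orthogonal projection onto the normal space of $\tilde u$. Since
$$
\delta E=S_\ell(g-\delta\Sigma'-u^\sharp e)+S_\ell(u^\sharp e)-\tilde u^\sharp e,
$$
Lemma \ref{l:mollify} shows that $E,H,P$ satisfy \eqref{e:data}. The constants depend only on $M,m,\gamma$, and \emph{not} on $\Sigma'$.

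We may therefore take $\kappa$ and $\Sigma$ from Proposition \ref{p:stage}, with $\kappa\leq1/2$ so small that $C_0\leq\frac14\kappa^{1-1/\alpha}$, and then define $\Sigma'=(1-\kappa^2)^{-1}\Sigma$. From now on constants may depend on $\kappa$ and $\Sigma$. The proposition gives a normal field $\phi$ and a $1$-form $w$ satisfying \eqref{e:s1}--\eqref{e:s3}.

In the setting of Theorem \ref{t:three} we use Proposition \ref{p:stage3} instead. Let $\mathbf n$ be the unit normal of $\tilde u$, so that $d\mathbf n=O(\delta^{1/2}\ell^{-1};\ell^{-1})$. Apply Proposition \ref{p:stage3} to $E$ and $\mathbf n\cdot H$, call the resulting scalar function $\phi_*$, and put $\phi=\phi_*\mathbf n$. Then
$$
\|\phi^\sharp e-d\phi_*^2\|_0=\|\phi_*^2\,\mathbf n^\sharp e\|_0\leq C\delta,\qquad\|\phi\|_2\leq\|\phi_*\|_2+C\delta^{1/2}\ell^{-1}.
$$
So in both cases, for small $\delta_*$, the bounds \eqref{e:s1}--\eqref{e:s3} hold with $\frac13$ in place of $\frac14$.

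\medskip
{\bf Step 2. Perturbation.} Let $\tau=d\tilde u\big((\tilde u^\sharp e)^{-1}w\big)$ be the tangent field with $\tau\cdot d\tilde u=w$. By \eqref{e:s3}, $\|\tau\|_k\leq C\ell^{1-k}$ for $k\leq2$. Define
$$
v=\tilde u+z,\qquad z=\delta^{1/2}\phi+\tfrac12\delta\,\tau .
$$
Then \eqref{e:incr} holds. Differentiating the identity $2z\cdot d\tilde u=\delta w$, we obtain
\begin{align*}
v^\sharp e&=\tilde u^\sharp e+\delta\,\sym\nabla w-2z\cdot\nabla^2\tilde u+z^\sharp e\\
&=\tilde u^\sharp e+\delta\big(\phi^\sharp e-2\phi\cdot H+\sym\nabla w\big)+\mathcal R,\qquad\|\mathcal R\|_0\leq C\delta^{3/2}.
\end{align*}
Now $\tilde u^\sharp e+\delta E=S_\ell(g-\delta\Sigma')$ and $\Sigma'-\Sigma=\kappa^2\Sigma'$. Using \eqref{e:m1}, we arrive at
\begin{align*}
\|g-\kappa^2\delta\Sigma'-v^\sharp e\|_0&\leq\tfrac13\kappa^2\delta+C\delta^{3/2}+C\ell^\beta,\\
\|v\|_2&\leq\big(C_0+\tfrac13\kappa^{1-1/\alpha}+C\delta^{1/2}\big)\,\delta^{1/2}\ell^{-1}.
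\end{align*}
If $\delta_*$ and $c$ are small enough, the right-hand sides are at most $\kappa^2\delta$ and $\kappa^{1-1/\alpha}\delta^{1/2}\ell^{-1}$ respectively. These are the first two conditions in \eqref{e:hyp} for the new parameters. The third is clear, and the fourth holds because $\beta/\alpha\geq2$.
\end{proof}

\subsection{Proof of Theorems \ref{t:global} and \ref{t:three}}
Choose $\alpha_1>\alpha$ in the range allowed by the theorem in question, and let $\kappa,\Sigma',\delta_*,c,C$ be given by Proposition \ref{p:nonlinear} for $\alpha_1$.

Multiplying $u$ by a constant slightly smaller than $1$, we may assume $u^\sharp e<g$. Let $\delta_0\leq\delta_*$ be small. Then $u^\sharp e<g'$ for some smooth metric $g'$ with $\|g-\delta_0\Sigma'-g'\|_0\leq\delta_0/2$. Apply (A) to $g'$ and approximate the result in $C^1$ by a smooth map. This gives a smooth immersion $u_0$ with
$$
\|u_0-u\|_0\leq\e/2,\qquad\|g-\delta_0\Sigma'-u_0^\sharp e\|_0\leq\delta_0,
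$$
which is an embedding if $u$ is one. For every sufficiently small $\ell_0$ the triple $(u_0,\delta_0,\ell_0)$ satisfies \eqref{e:hyp}.

Iterating Proposition \ref{p:nonlinear}, we obtain maps $u_q$ which satisfy \eqref{e:hyp} with
$$
\delta_q=\kappa^{2q}\delta_0,\qquad\ell_q=\kappa^{q/\alpha_1}\ell_0 .
$$
By \eqref{e:incr} and interpolation between $C^1$ and $C^2$,
$$
\|u_{q+1}-u_q\|_{C^{1,\alpha}}\leq C'\delta_q^{1/2}\ell_q^{-\alpha}=C'\delta_0^{1/2}\ell_0^{-\alpha}\,\kappa^{q(1-\alpha/\alpha_1)} .
$$
Hence $u_q$ converges in $C^{1,\alpha}$ to a map $v$, and $v^\sharp e=g$ because $\delta_q\to0$. Summing \eqref{e:incr},
\begin{equation}\label{e:final}
\|v-u_0\|_1\leq2C\delta_0^{1/2},\qquad\|v-u_0\|_0\leq2C\delta_0^{1/2}\ell_0 .
\end{equation}
For small $\ell_0$ this gives $\|v-u\|_0\leq\e$.

Finally, let $u_0$ be an embedding and let $\dist$ be the length distance of $g_*$. For small $\delta_0$ we have $u_0^\sharp e\geq(2\gamma)^{-1}g_*$. So there is $r>0$, depending on $u_0$, such that
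$$
|u_0(p)-u_0(p')|\geq(3\gamma)^{-1/2}\dist(p,p')\qquad\text{whenever }\dist(p,p')\leq r .
$$
We may assume that $\delta_0$ was chosen with $2C\delta_0^{1/2}<(3\gamma)^{-1/2}$. Then the first bound in \eqref{e:final} shows that $v$ separates distinct points at distance at most $r$. On the remaining pairs $|u_0(p)-u_0(p')|$ has a positive lower bound, by compactness. Since $\ell_0$ is chosen after $u_0$, the second bound in \eqref{e:final} shows that $v$ separates these pairs too, once $\ell_0$ is small. Thus $v$ is an injective immersion of a compact manifold, hence an embedding.\qed

\begin{thebibliography}{99}

\bibitem{Bor59} Yu.~F. Borisov, On the connection between the spatial form of smooth surfaces and their intrinsic geometry. \emph{Vestnik Leningrad. Univ.} 14 (1959), no.~13, 20--26.

\bibitem{Bor65} Yu.~F. Borisov, $C^{1,\alpha}$-isometric immersions of Riemannian spaces. \emph{Dokl. Akad. Nauk SSSR} 163 (1965), 11--13.

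\bibitem{CHI} W.~Cao, J.~Hirsch and D.~Inauen, A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent. arXiv:2503.13867.

\bibitem{CHIL} W.~Cao, J.~Hirsch, D.~Inauen and M.~Lewicka, Full flexibility of the Monge--Amp\`ere system in codimension $d_*-d+1$. arXiv:2603.28909.

\bibitem{CS} W.~Cao and L.~Sz\'ekelyhidi Jr., Global Nash--Kuiper theorem for compact manifolds. \emph{J. Differential Geom.} 122 (2022), 35--68.

\bibitem{CDS} S.~Conti, C.~De Lellis and L.~Sz\'ekelyhidi Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings. In \emph{Nonlinear partial differential equations}, Abel Symp. 7, Springer, 2012, 83--116. arXiv:0905.0370.

\bibitem{DI} C.~De Lellis and D.~Inauen, $C^{1,\alpha}$ isometric embeddings of polar caps. \emph{Adv. Math.} 363 (2020), 106996.

\bibitem{DIS} C.~De Lellis, D.~Inauen and L.~Sz\'ekelyhidi Jr., A Nash--Kuiper theorem for $C^{1,1/5-\delta}$ immersions of surfaces in 3 dimensions. \emph{Rev. Mat. Iberoam.} 34 (2018), 1119--1152.

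\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi Jr., Dissipative continuous Euler flows. \emph{Invent. Math.} 193 (2013), 377--407.

\bibitem{Gromov} M.~Gromov, Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems. \emph{Bull. Amer. Math. Soc.} 54 (2017), 173--245.

\bibitem{Inauen} D.~Inauen, Flexibility of codimension one $C^{1,\theta}$ isometric immersions. arXiv:2603.08382.

\bibitem{IL} D.~Inauen and M.~Lewicka, Flexibility for the Monge--Amp\`ere system implies flexibility for isometric immersions into Riemannian manifolds. arXiv:2611.24712.

\bibitem{Kallen} A.~K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity. \emph{Ark. Mat.} 16 (1978), 29--50.

\bibitem{Kuiper} N.~H. Kuiper, On $C^1$-isometric imbeddings. I, II. \emph{Indag. Math.} 17 (1955), 545--556, 683--689.

\bibitem{LL} M.~Lewicka and H.~Li, Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films. arXiv:2607.15838.

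\bibitem{LP} M.~Lewicka and M.~R. Pakzad, Convex integration for the Monge--Amp\`ere equation in two dimensions. \emph{Anal. PDE} 10 (2017), 695--727.

\bibitem{Nash} J.~Nash, $C^1$ isometric imbeddings. \emph{Ann. of Math.} 60 (1954), 383--396.

\bibitem{Zhao} Z.~Zhao, A Nash--Kuiper theorem for isometric immersions in a high codimension. arXiv:2507.15808.

\end{thebibliography}

\end{document}
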